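\documentclass{amsart}
\usepackage{amsmath,amsfonts,amsthm,amssymb}

\renewcommand{\leq}{\leqslant}
\renewcommand{\geq}{\geqslant}
\newcommand{\bbc}{\mathbb{C}}
\newcommand{\bbr}{\mathbb{R}}
\newcommand{\bbq}{\mathbb{Q}}
\newcommand{\bbp}{\mathbb{P}}
\newcommand{\bbe}{\mathbb{E}}
\newcommand{\ls}{\lesssim}
\newcommand{\gs}{\gtrsim}
\newcommand{\abs}[1]{\lvert #1\rvert}
\newcommand{\norm}[1]{\lVert #1\rVert}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\theoremstyle{definition}
\newtheorem{definition}{Definition}

\begin{document}

\title[Energies of translates and the sum-product problem]{Multiplicative energies of translates and the sum-product problem}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $A$ be a set of $n$ complex numbers. We show that, once $n^{2-\eta}$ pairs $(x,y)\in A^2$ are discarded, the differences $x-y$ with a common $y$ have essentially minimal multiplicative energy of any given order, as do all their subsets. We deduce that $\max(\abs{A+A},\abs{AA})\gg \abs{A}^{18/13+c}$ for some $c>0$. This exponent exceeds $1.3846$, whereas the best exponent in the literature, even for real sets, is below $1.339$.
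\end{abstract}

\maketitle

\section{Introduction}
All sets of numbers in this paper are finite subsets of $\bbc$. Our subject is the principle that an additive shift destroys multiplicative structure, which we measure as follows.

\begin{definition}[Excess]
Let $k\geq 2$ and let $F\subset\bbc^\times$ be non-empty. Write $T_k(F)$ for the number of solutions to
\begin{equation}\label{eq-rel}
x_1\cdots x_k=x_{k+1}\cdots x_{2k}\qquad (x_i\in F).
\end{equation}
The excess of $F$ is $\Lambda_k(F)=T_k(F)^{1/k}/\abs{F}$.
\end{definition}

We always have $1\leq \Lambda_k(F)\leq \abs{F}$. A geometric progression has excess $\gg_k\abs{F}^{1-1/k}$, while by the divisor bound every subset of $\{1,\ldots,n\}$ has excess $n^{o(1)}$. Our main theorem says that the translates $A-y$ of an arbitrary set obey the same divisor bound, outside an exceptional set of polynomially small density.

\begin{theorem}\label{th-main}
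For any $k\geq 2$ and $\epsilon>0$ there is $\eta>0$ such that the following holds for all large $n$. If $A\subset\bbc$ and $\abs{A}\leq n$, then there is $E\subseteq A^2$ with $\abs{E}\leq n^{-\eta}\abs{A}^2$ such that, for every $y\in A$, every non-empty
\[F\subseteq\{x-y : x\in A\setminus\{y\},\ (x,y)\notin E\}\]
satisfies $\Lambda_k(F)\leq n^\epsilon$.
\end{theorem}

Some exceptional set is needed, since $A$ could be a geometric progression together with $0$. The proof uses the product formula in a number field, and no incidence geometry. The bounds do not depend on the field or on the heights of the elements of $A$.

\subsection{Application 1: The sum-product problem}
Erd\H{o}s and Szemer\'{e}di \cite{ErSz83} asked for the largest $\theta$ such that $\max(\abs{A+A},\abs{AA})\geq\abs{A}^{\theta-o(1)}$ always holds. Over the reals $\theta<2$, as shown by Bloom, Sawin, Schildkraut, and Zhelezov \cite{BSSZ26}. Solymosi \cite{So09} proved $\theta\geq 4/3$, and Konyagin and Shkredov \cite{KoSh15} were the first to go past this. Their approach has been refined many times, for example by Rudnev and Stevens \cite{RuSt22}, Bloom \cite{Bl25}, Cushman \cite{Cu25}, and Zhang, Wang, and Zeng \cite{ZWZ26}. Bloom's exponent is $1270/951\approx 1.3354$, and the current record, due to Jia and Shen \cite{JiSh26}, is $1.338794$. For complex sets the exponent $4/3$ is due to Konyagin and Rudnev \cite{KoRu13}, with a small improvement by Basit and Lund \cite{BaLu19}.

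All of these lower bounds start from Solymosi's geometric argument. Starting from Theorem~\ref{th-main} instead, we obtain the following.

\begin{theorem}\label{th-sp}
There is $c>0$ such that, for any finite $A\subset\bbc$,
\[\max(\abs{A+A},\abs{AA})\gg\abs{A}^{18/13+c}\]
and
\[\max(\abs{A-A},\abs{AA})\gg\abs{A}^{18/13+c}.\]
\end{theorem}

For comparison, $18/13=\frac43+\frac{2}{39}\approx 1.3846$, so the gain over $4/3$ is more than nine times that of \cite{JiSh26}. We have not computed $c$. It depends on the power saving in Theorem~\ref{th-main}, and would be very small.

The source of the improvement can be described in Bloom's language of control \cite{Bl25}. If $A\subset\bbr_{>0}$ and $\abs{A+A}=K\abs{A}$, then the Szemer\'{e}di-Trotter theorem gives $A$ multiplicative control at most $K^2/\abs{A}$, and hence third multiplicative energy at most $K^2\abs{A}^3$ (both up to logarithms). We cover $A$ by blocks which capture the multiplicative coincidences of a typical pair. For energies counted within blocks, Theorem~\ref{th-main} replaces $K^2$ by $K$, and gives a matching bound for $T_3$.

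\subsection{Application 2: Differences in sets with few products}
Theorem~\ref{th-main} also limits how often differences can fall into a multiplicatively structured set.

\begin{theorem}\label{th-diff}
For any $k\geq2$ and $\epsilon>0$ there is $\eta>0$ such that, if $A\subset \bbc$ and $G\subset\bbc^\times$ satisfy $\abs{G^{(k)}}\leq\abs{A}^{(1-\epsilon)k}$, then
\[\#\{(x,y)\in A^2: x-y\in G\}\ll_{k,\epsilon}\abs{A}^{2-\eta}.\]
\end{theorem}

Here $G^{(k)}$ is the $k$-fold product set. The example $A=G=\{1,\ldots,n\}$ shows that $\epsilon$ cannot be taken to be $0$.

Section~\ref{sec-excess} describes the ideas we have borrowed and records some basic facts about excess. Section~\ref{sec-apps} deduces Theorems~\ref{th-sp} and \ref{th-diff} from Theorem~\ref{th-main}, which is then proved in Sections~\ref{sec-extremal} and \ref{sec-final}.

\subsection{Notation and conventions}
We write $r_{XY}(z)$ and $r_{X/Y}(z)$ for the number of representations of $z$ as $xy$ and as $x/y$, with $x\in X$ and $y\in Y$. A solution of \eqref{eq-rel} is trivial if one side is a permutation of the other. Fourier transforms are taken on a finitely generated subgroup of $\bbc^\times$ containing everything in sight, with the Haar probability measure on its dual, so that $T_k(F)=\int\abs{\widehat{1_F}}^{2k}$. Shannon entropy and mutual information are denoted by $\mathbf{H}$ and $\mathbf{I}$. The symbols $\ll$ and $O(\cdot)$ have their usual meanings; the parameters on which they may depend are specified in each section.

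\section{Excess}\label{sec-excess}

\subsection{Related ideas in the literature}
The closest precedent for the proof of Theorem~\ref{th-main} is OpenAI's proof of the weak pinned distance conjecture \cite{OA26}. To it we owe the general strategy: move the configuration to a number field, pass to an extremal subconfiguration, and read the product formula as an identity for overlaps of balls, which forces a variance to be small. That identity is also the mechanism of Gallagher's larger sieve \cite{Ga71}. Combining valuations with H\"{o}lder's inequality goes back to Chang \cite{Ch03}; see Zhang, Zeng, and Wang \cite{ZZW26} for recent sum-product results, proved using valuations, for sets with few prime factors in a fixed number field.

In the proof of Theorem~\ref{th-sp}, the count of triples in Lemma~\ref{lem-triples} is a variant of arguments of Schoen and Shkredov \cite{ScSh11}, Rudnev and Stevens \cite{RuSt22}, and Cushman \cite{Cu25} (see also \cite[Section 4]{Bl25}). Cushman, Demeter, and Wu \cite{CDW26} combined such a count with a sharp three-fold energy bound for convex sets, and we do the same multiplicatively. Lemma~\ref{lem-fibres} rests on the monotonicity of entropy increments, due to Kaimanovich and Vershik \cite{KaVe83}, and on a fibring computation in the spirit of Gowers, Green, Manners, and Tao \cite{GGMT25}. The covering in Lemma~\ref{lem-dichotomy} is the ball-growing construction of Awerbuch and Peleg \cite{AwPe90}. We prove everything that we need from these sources.

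\subsection{Regular sets}
Fix $k$ and write $\Lambda=\Lambda_k$. We call $F$ \emph{regular} if $\Lambda(F')\leq\Lambda(F)$ for all non-empty $F'\subseteq F$. Every part of a regular set takes its share of the solutions to \eqref{eq-rel}, which has the following consequence.

\begin{lemma}\label{lem-regular}
Let $F$ be regular and let $F',F''\subseteq F$, where $F'$ is non-empty and $\Lambda(F')\leq\theta\Lambda(F)$. Suppose that every solution to \eqref{eq-rel} with $x_1\in F'$ has $x_j\in F''$ for some $j\neq1$. Then
\[\abs{F'}\leq(2k)^4\theta\abs{F''}.\]
In particular, a subset of $F$ with only trivial solutions has size at most $(2k)^5\abs{F}/\Lambda(F)$.
\end{lemma}
\begin{proof}
By regularity, applied to $F\setminus F'$, the number of solutions with some entry in $F'$ is at least
\[\Lambda(F)^k\big(\abs{F}^k-(\abs{F}-\abs{F'})^k\big)\geq\Lambda(F)^k\abs{F}^{k-1}\abs{F'}.\]
By symmetry a proportion at least $1/2k$ of these have $x_1\in F'$. On the other hand, by H\"{o}lder's inequality on the Fourier side, the number of solutions with $x_1\in F'$ and $x_j\in F''$ is at most
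\[T_k(F')^{1/2k}T_k(F'')^{1/2k}T_k(F)^{1-1/k}\leq\Lambda(F)^k\abs{F}^{k-1}(\theta\abs{F'}\abs{F''})^{1/2}.\]
Summing over $j$ gives the first claim. For the second take $F''=F$, and note that a set with only trivial solutions has excess at most $(k!)^{1/k}\leq k$.
\end{proof}

\subsection{Thin sets}
For the applications we need sets all of whose large subsets have large excess. The following definition is relative to a large parameter $n$.

\begin{definition}[Thin sets]
A set $W\subset\bbc^\times$ is $(b,\delta)$-thin if there are finitely supported probability measures $p,q$ on $\bbc^\times$, with $p$ supported on at most $n^b$ points, such that
\[\sum_z\sqrt{p(z)q(xz)}\geq n^{-\delta}\quad\text{for all }x\in W.\]
\end{definition}

\begin{lemma}\label{lem-thin}
Let $W$ be $(b,\delta)$-thin.
\begin{enumerate}
\item Subsets and dilates of $W$ and of $W^{-1}$ are $(b,\delta)$-thin.
\item A union of at most $n^\gamma$ dilates of $W$ is $(b,\delta+\gamma/2)$-thin.
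\item $W^{(s)}$ is $(sb,s\delta)$-thin.
\item If $k\geq b/\delta$ then $\Lambda_k(F)\geq n^{-3\delta}\abs{F}$ for all non-empty $F\subseteq W$.
\end{enumerate}
\end{lemma}
\begin{proof}
For (1), dilate $q$, or invert both measures. For (2), average the dilates of $q$. For (3), take $s$-fold convolutions of $p$ and $q$ and apply the Cauchy-Schwarz inequality. For (4), let $\phi=\sqrt p$ and let $\mu$ be the uniform measure on $F$. Then $\langle\mu\ast\phi,\sqrt q\rangle\geq n^{-\delta}$, so $\int\abs{\widehat\mu}^2\abs{\widehat\phi}^2\geq n^{-2\delta}$. Since $\abs{\widehat\phi}^2$ has integral $1$ and is bounded by $n^b$, Jensen's inequality gives
\[\abs{F}^{-2k}T_k(F)\geq n^{-b}\int\abs{\widehat\mu}^{2k}\abs{\widehat\phi}^2\geq n^{-b-2\delta k}.\qedhere\]
\end{proof}

The next lemma says that, in any set, many of the representations of a typical product differ from one another by elements of a single thin set.

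\begin{lemma}\label{lem-fibres}
For any $\delta>0$ there is $b$ such that the following holds for large $n$. If $A\subset\bbc^\times$ and $1\leq \abs{A}\leq n$, then there is a $(b,\delta)$-thin set $W=W^{-1}$ containing $1$ such that, for all but $\abs{A}^2/200$ pairs $(x,y)\in A^2$,
\[\#\{(x',y')\in A^2: x'y'=xy,\ x'/x\in W\}\geq n^{-\delta}r_{AA}(xy).\]
\end{lemma}
\begin{proof}
Let $X,Y$ be uniform on $A$, and let $C_j,C_j'$ be products of $j$ uniform elements of $A$, all of these being independent. The numbers
\[\kappa_j=\mathbf{H}(C_{j+1})-\mathbf{H}(C_j)=\mathbf{I}(X;XC_j)\]
lie in $[0,\log n]$, and are non-increasing by the data processing inequality. Hence there is $j\ll_\delta1$ with $\kappa_j-\kappa_{3j}\leq\frac{\delta}{12000}\log n$. Writing $C=C_j$ and $C'=C_j'$, we have
\begin{align*}
\mathbf{I}(X;XC\mid XY)
&\leq \mathbf{I}(X,Y;XC,YC')-\mathbf{I}(XY;XC,YC')\\
&\leq 2\kappa_j-\mathbf{I}(XY;XYCC')\\
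&=2\kappa_j-\kappa_{2j}-\kappa_{2j+1}\leq\tfrac{\delta}{6000}\log n.
\end{align*}
Let $p$ be the law of $C$, put $\beta(\xi)=\sum_z\sqrt{p(z)p(\xi z)}$, and let $W=\{\xi:\beta(\xi)\geq n^{-\delta}\}$. This set is symmetric, contains $1$, and is $(j,\delta)$-thin.

For $u\in AA$ let $F_u=A\cap uA^{-1}$. Let $p_x$ be the law of $xC$ and let $q_u$ be the average of $p_x$ over $x\in F_u$. Call $x\in F_u$ typical if $\sum_z p_x\log(p_x/q_u)\leq\frac\delta6\log n$. The mutual information above is the mean of this non-negative quantity, so $X$ is typical in $F_{XY}$ with probability at least $0.999$.

For typical $x$ let $\tilde p_x$ be the restriction of $p_x$ to the set where $p_x\leq n^{\delta/2}q_u$. The negative terms of $\sum p_x\log(p_x/q_u)$ sum to at least $-1$, so by Markov's inequality $\tilde p_x$ has mass at least $1/2$. For any non-empty set $G\subseteq F_u$ of typical points, the Cauchy-Schwarz inequality therefore gives
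\[\frac{1}{\abs{G}^2}\sum_{x,x'\in G}\beta(x'/x)\geq n^{-\delta/2}\sum_z\frac{1}{q_u(z)}\Big(\frac1{\abs G}\sum_{x\in G}\tilde p_x(z)\Big)^2\geq\tfrac14n^{-\delta/2}.\]
Take $G$ to be the set of typical $x$ with $\abs{F_u\cap xW}<n^{-\delta}\abs{F_u}$. The left-hand side is then at most $2n^{-\delta}\abs{F_u}/\abs{G}$. Thus $\abs{G}\leq8n^{-\delta/2}\abs{F_u}$, and summing over $u$ finishes the proof.
\end{proof}

\section{Applications}\label{sec-apps}

\subsection{Application 1: Sum-product}
Throughout this subsection $A\subset\bbc^\times$ has size $n$, which is large in terms of all other parameters. We put
\[S=\abs{A+A}\quad\text{and}\quad P=\abs{AA}.\]
The sumset enters only through Lemma~\ref{lem-popular}. Its proof works equally well for $S=\abs{A-A}$ after a change of sign, so we will not treat differences separately.

A \emph{$(b,\delta)$-family} is a finite collection of $(b,\delta)$-thin sets $A_i\subseteq A$, called blocks, such that no element lies in more than $n^\delta$ blocks. Given such a family we write
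\[\Omega=\{(x,i):x\in A_i\}\quad\text{and}\quad R=\max_i\abs{A_i},\]
so that $\abs{\Omega}\leq n^{1+\delta}$. For $p=(x,i)$ and $q=(y,j)$ in $\Omega$, and $\xi\in\bbc^\times$, put
\[r(p,q)=r_{A_i/A_j}(x/y),\qquad\Omega_\xi=\{(x,i)\in\Omega:\xi x\in A_i\},\qquad w(\xi)=\abs{\Omega_\xi}.\]
Then $w(\xi)=w(1/\xi)$ and
\begin{equation}\label{eq-dual}
r(p,q)=\#\{\xi:p,q\in\Omega_\xi\}.
\end{equation}
The case to keep in mind is a single block, when both $r$ and $w$ count representations of ratios. We write $X\ls Y$ for $X\leq n^{O(\delta)}Y$. Implied constants in this subsection are absolute.

The key point is that popular ratios are sparse in every large subset of $\Omega$.

\begin{lemma}\label{lem-popular}
For any $b,\delta>0$ there is $\eta>0$ such that the following holds for every $(b,\delta)$-family. If $\rho>0$ and $X,Y\subseteq\Omega$ both have size at least $n^{10\delta}S/\rho$, then
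\[\#\{(p,q)\in X\times Y:r(p,q)\geq\rho\}\leq n^{-\eta}\abs{X}\abs{Y}.\]
\end{lemma}
\begin{proof}
Call the pairs being counted popular, and let $\beta$ be their density. We may assume that $\rho\leq n\leq S$. Put $t=\lceil n^{7\delta}S/\rho\rceil$, so that
\[n^{7\delta}\leq t\leq2n^{-3\delta}\min(\abs X,\abs Y)\leq n/2.\]
Sample $t$ points independently from each of $X$ and $Y$, and discard any sample whose first coordinate is repeated on its own side. A given sample is discarded with probability at most $2n^{-2\delta}$. We can therefore find $X'\subseteq X$ and $Y'\subseteq Y$ of size at most $t$, each with distinct first coordinates, which span at least $(\beta-4n^{-2\delta})t^2$ popular pairs.

Apply Theorem~\ref{th-main}, with $k=\lceil b/\delta\rceil+1$ and $\epsilon=\delta$, to the set consisting of the numbers $x$ with $(x,i)\in X'$ and the numbers $-y$ with $(y,j)\in Y'$. Remove the pairs for which $(x,-y)$ is exceptional or $x+y=0$. There are at most $4n^{-\eta'}t^2+t$ of these, where $\eta'=\eta'(b,\delta)>0$.

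Fix $q=(y,j)\in Y'$. For each $p=(x,i)\in X'$ which still forms a popular pair with $q$, the set
\[\mathcal{O}_p=\{x'+y':x'\in A_i,\ y'\in A_j,\ x'/y'=x/y\}\subseteq A+A\]
has at least $\rho$ elements, all non-zero, because $x'+y'=(x+y)y'/y$. If $s\in\mathcal{O}_p$ then $x+y\in syA_j^{-1}$. So for fixed $s$ the set $F$ of all such $x+y$ is thin, and by Lemma~\ref{lem-thin} and Theorem~\ref{th-main}
\[n^{-3\delta}\abs{F}\leq\Lambda_k(F)\leq n^\delta.\]
Each $s$ thus lies in at most $n^{4\delta}$ of the sets $\mathcal{O}_p$, and there are at most $n^{4\delta}S/\rho\leq n^{-3\delta}t$ choices for $p$. Altogether $\beta\ll n^{-\eta'}+n^{-2\delta}$.
\end{proof}

This yields two energy bounds. Let $\mathcal{T}$ be the number of ways to choose indices $i,j,l$ and elements $x,x'\in A_i$, $y,y'\in A_j$, and $z,z'\in A_l$ with $xyz=x'y'z'$.

\begin{lemma}\label{lem-energies}
For any $(b,\delta)$-family,
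\[\sum_\xi w(\xi)^3\ls Sn^2\quad\text{and}\quad\mathcal{T}\ls Sn^2R.\]
\end{lemma}
\begin{proof}
If $\tau\leq w(\xi)<2\tau$ then, by Lemma~\ref{lem-popular}, at least half of the pairs in $\Omega_\xi^2$ have $r(p,q)<n^{10\delta}S/\tau$. By \eqref{eq-dual} the sum of $w(\xi)^2$ over such $\xi$ is at most $2\abs{\Omega}^2n^{10\delta}S/\tau$. Summing over dyadic $\tau$ gives the first bound.

For the second, write $r_{ij}=r_{A_i/A_j}$. Grouping the variables as $x/y'$, $y/z'$, and $z/x'$ shows that
\[\mathcal{T}=\sum_{i,j,l}\sum_{\lambda_1\lambda_2\lambda_3=1}r_{ij}(\lambda_1)r_{jl}(\lambda_2)r_{li}(\lambda_3).\]
Choose dyadic $\rho_1,\rho_2,\rho_3$ such that the terms whose $s$th factor lies in $[\rho_s,2\rho_s)$, for $s=1,2,3$, contribute $\gg\mathcal{T}/(\log n)^3$. By cyclic symmetry we may assume that $\rho_1$ is the largest. For an index $l$ and $\zeta\in\bbc^\times$ let
\begin{align*}
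X_{l,\zeta}&=\{(x,i)\in\Omega:r_{li}(\zeta/x)\in[\rho_3,2\rho_3)\},\\
Y_{l,\zeta}&=\{(y,j)\in\Omega:r_{jl}(y/\zeta)\in[\rho_2,2\rho_2)\}.
\end{align*}
Writing $\lambda_1=x/y$ and $\zeta=x\lambda_3$, we obtain
\[\frac{\mathcal{T}}{(\log n)^3}\ll\rho_2\rho_3\sum_{l,\zeta}\#\{(p,q)\in X_{l,\zeta}\times Y_{l,\zeta}:r(p,q)\geq\rho_1\},\]
and also $\rho_2\rho_3\sum_{l,\zeta}\abs{X_{l,\zeta}}\abs{Y_{l,\zeta}}\leq\mathcal{T}$. By Lemma~\ref{lem-popular}, the terms in which both sets have size at least $n^{10\delta}S/\rho_1$ contribute at most $n^{-\eta}\mathcal{T}$, which is absorbed by the left-hand side. Since $\rho_2,\rho_3\leq\rho_1$, the other terms contribute at most
\[n^{10\delta}S\sum_{l,\zeta}\big(\rho_3\abs{X_{l,\zeta}}+\rho_2\abs{Y_{l,\zeta}}\big)\leq2n^{10\delta}S\sum_{i,l}\abs{A_i}^2\abs{A_l}\ls Sn^2R.\qedhere\]
\end{proof}

We now bring in the product set. Put $\rho_0=n^{2-2\delta}/P$, and say that $(x,i),(z,l)\in\Omega$ are \emph{adjacent} if $r_{A_iA_l}(xz)\geq\rho_0$. We call the family \emph{rich} if there is $\Omega'\subseteq\Omega$, of size at least $n/10^4$, in which at least $9/10$ of the ordered pairs are adjacent. For $p=(x,i)$ and $q=(y,j)$ define
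\[\omega(p,q)=\begin{cases}r(p,q)&\text{if }i\neq j,\\ w(x/y)&\text{if }i=j.\end{cases}\]
Note that $\omega\geq r$, with equality when there is only one block.

\begin{lemma}\label{lem-triples}
For any rich $(b,\delta)$-family there are $\rho\geq1$ and $\Gamma\subseteq\Omega^2$, with $\rho\leq\omega<2\rho$ on $\Gamma$, such that
\[Q=\sum_\xi w(\xi)\abs{\Gamma\cap\Omega_\xi^2}\]
satisfies
\begin{equation}\label{eq-Q}
n^{12}\ls QS^{3/2}P^4R\quad\text{and}\quad n^8\abs{\Gamma}\ls QSP^3R.
\end{equation}
\end{lemma}
\begin{proof}
Let $U$ be the set of points of $\Omega'$ adjacent to at least $2/3$ of $\Omega'$. Then $\abs{U}\geq0.7\abs{\Omega'}$, so $U$ spans $\gg n^2$ adjacent pairs, and any two points of $U$ have $\gg n$ common neighbours. On adjacent pairs the triple $(i,l,xz)$ takes at most $\abs{\Omega}^2/\rho_0$ values. If $U_\xi=\{(x,i)\in U:(\xi x,i)\in U\}$, then the Cauchy-Schwarz inequality gives
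\[\sum_\xi\abs{U_\xi}^2\gs n^2\rho_0.\]

We claim that this sum is $\ls\sum_{p,q\in U}\min(\omega(p,q),S^{1/2})$. If $\abs{U_\xi}\leq S^{1/2}$, then each of the $\abs{U_\xi}$ pairs $((x,i),(\xi x,i))$ in $U^2$ has $\min(\omega,S^{1/2})\geq\abs{U_\xi}$, which deals with these $\xi$. If $\abs{U_\xi}>S^{1/2}$, then by Lemma~\ref{lem-popular} at least half of the pairs in $U_\xi^2$ have $r<n^{10\delta}S^{1/2}$. By \eqref{eq-dual} these $\xi$ contribute at most twice the sum of $r$ over the pairs in $U^2$ with $r<n^{10\delta}S^{1/2}$. This proves the claim. By dyadic pigeonholing there is $\Gamma\subseteq U^2$ on which $\rho\leq\omega<2\rho$, with
\begin{equation}\label{eq-Gamma}
\abs{\Gamma}\min(\rho,S^{1/2})\gs n^2\rho_0.
\end{equation}

There are $\gg n\abs{\Gamma}$ triples $((x,i),(y,j),(z,l))$ in which the first two points form a pair in $\Gamma$ and the third is adjacent to both. Map each to $(i,j,l,xz,yz)$. Two triples have the same image only if one is obtained from the other by replacing $(x,y,z)$ with $(\xi x,\xi y,z/\xi)$, so there are at most $Q$ ordered pairs of triples with equal images. Hence there are $\gg n^2\abs{\Gamma}^2/Q$ distinct images.

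Given an image $(i,j,l,s,s')$, there are at least $\rho_0^2$ ways to write $s=x_1z_1$ and $s'=y_1z_2$ with $x_1\in A_i$, $y_1\in A_j$, and $z_1,z_2\in A_l$. There are also at least $\rho$ ways to write $s/s'=u/u'$, where $(u,u')\in A_i\times A_j$ if $i\neq j$, and where $u,u'$ come from a common block, chosen along with them, if $i=j$. In either case $x_1z_1u'=y_1z_2u$ is a solution counted by $\mathcal{T}$, and within each of the two cases the solution determines the image and all the choices. Therefore, by Lemma~\ref{lem-energies},
\[n^2\abs{\Gamma}^2\rho\rho_0^2/Q\ll\mathcal{T}\ls Sn^2R.\]
By \eqref{eq-Gamma} we have both $\abs{\Gamma}^2\rho\gs n^4\rho_0^2S^{-1/2}$ and $\abs{\Gamma}\rho\gs n^2\rho_0$. These give the two bounds in \eqref{eq-Q}.
\end{proof}

Since $Q\leq\sum w(\xi)^3\ls Sn^2$, the existence of a rich family implies
\begin{equation}\label{eq-basic}
S^{5/2}P^4\gs n^9\cdot\frac nR,
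\end{equation}
which is the source of the exponent $18/13$. We next construct rich families. Either their blocks are small, so that \eqref{eq-basic} gives more than $18/13$, or a large part of $A$ is itself thin.

\begin{lemma}\label{lem-dichotomy}
For any $\gamma>0$ there are $b,c>0$ such that either $\max(S,P)\geq n^{18/13+c}$, or every $A'\subseteq A$ with $\abs{A'}\geq n/100$ has a $(b,\gamma)$-thin subset of size at least $\abs{A'}/100$.
\end{lemma}
\begin{proof}
Let $\delta$ be a sufficiently small constant multiple of $\gamma$ and let $L=\lceil2/\delta\rceil$. Let $W$ be given by Lemma~\ref{lem-fibres} applied to $A'$ with parameter $\delta/2L$. By Lemma~\ref{lem-thin} the set $W^{(2L)}$ is $(b,\delta)$-thin for some $b=b(\gamma)$. We will construct blocks $A_i\subseteq A'$, each inside a dilate of $W^{(2L)}$, and give each $x\in A'$ a home block $A_{i(x)}\supseteq A'\cap xW$.

The construction proceeds in rounds. At the start of a round let $D$ be the set of points with no home. Pick $u\in D$. Since $\abs{D}\leq n$, there is an even $s\leq2L-2$ such that
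\[\abs{D\cap uW^{(s+2)}}\leq n^{\delta/2}\abs{D\cap uW^{(s)}},\]
where $W^{(0)}=\{1\}$. Put $D_0=D\cap uW^{(s)}$, make $A'\cap D_0W$ the home block of all points of $D_0$, and remove $uW^{(s+2)}$ from $D$. Repeat until $D$ is empty. The blocks made in one round are disjoint, because later choices of $D_0$ avoid $D_0W^{(2)}$. Each round finds homes for a proportion at least $n^{-\delta/2}$ of the remaining points, so at most $n^{\delta}$ rounds are needed. We obtain a $(b,\delta)$-family.

All but $\abs{A'}^2/200$ pairs in $A'$ have $r_{A'A'}(xz)\geq\abs{A'}^2/200P$. By the choice of $W$, it follows that $(x,i(x))$ and $(z,i(z))$ are adjacent for at least $99/100$ of the pairs $x,z\in A'$.

At most $n^{\delta+\gamma/2}$ blocks have size greater than $n^{1-\gamma/2}$, so their union is $(b,\gamma)$-thin by Lemma~\ref{lem-thin}. If this union has size at least $\abs{A'}/100$ we are done. Otherwise discard these blocks. The points $(x,i(x))$ with $x$ outside their union show that the remaining family is rich. It has $R\leq n^{1-\gamma/2}$, so \eqref{eq-basic} gives $\max(S,P)^{13/2}\geq n^{9+\gamma/4}$.
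\end{proof}

When there is only one block, the power saving in Lemma~\ref{lem-popular} improves the trivial bound for $Q$.

\begin{proof}[Proof of Theorem~\ref{th-sp}]
We may assume that $0\notin A$ and that $n=\abs{A}$ is large. Let $\delta_1=1/200$. By Lemma~\ref{lem-dichotomy} we may assume that $A$ has a $(b_1,\delta_1)$-thin subset $A'$ of size at least $n/100$. Let $\eta_1$ be the exponent given by Lemma~\ref{lem-popular} for $(b_1,\delta_1)$, and let $\delta>0$ be sufficiently small in terms of $\eta_1$. By Lemma~\ref{lem-dichotomy} again, we may assume that $A'$ has a $(b,\delta)$-thin subset $A''$ of size at least $n/10^4$.

The single block $A''$ is both a $(b_1,\delta_1)$-family and a $(b,\delta)$-family, and as the latter it is rich, because $\abs{A''A''}\leq P$. Take $\Gamma$, $\rho$, and $Q$ from Lemma~\ref{lem-triples}, with $\ls$ hiding factors $n^{O(\delta)}$. Here $\rho\leq r<2\rho$ on $\Gamma$.

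If $w(\xi)\geq n^{10\delta_1}S/\rho$, then Lemma~\ref{lem-popular} with parameters $(b_1,\delta_1)$ gives $\abs{\Gamma\cap\Omega_\xi^2}\leq n^{-\eta_1}w(\xi)^2$. For the other $\xi$ we use $\sum_\xi\abs{\Gamma\cap\Omega_\xi^2}\leq2\rho\abs{\Gamma}$, which follows from \eqref{eq-dual}. By Lemma~\ref{lem-energies},
\[Q\ls n^{2-\eta_1}S+n^{1/20}S\abs{\Gamma}.\]
According to which term is larger, one of the two bounds in \eqref{eq-Q} yields
\[S^{5/2}P^4\gs n^{9+\eta_1}\quad\text{or}\quad S^2P^3\gs n^{7-1/20}.\]
Thus $\max(S,P)\gs n^{18/13+2\eta_1/13}$ or $\max(S,P)\gs n^{1.39}$. Since $1.39>18/13$, the theorem follows once $\delta$ is small enough.
\end{proof}

\subsection{Application 2: Differences in sets with few products}

\begin{proof}[Proof of Theorem~\ref{th-diff}]
Let $n=\abs{A}$ be large and apply Theorem~\ref{th-main} with $\epsilon/2$ in place of $\epsilon$. Fix $y\in A$ and let $F$ be the set of $x-y\in G$ with $x\in A$ and $(x,y)\notin E$. By the Cauchy-Schwarz inequality $T_k(F)\geq\abs{F}^{2k}/\abs{G^{(k)}}$, and so $\abs{F}\leq n^{1-\epsilon/2}$. The number of pairs is therefore at most $\abs{E}+n^{2-\epsilon/2}$.
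\end{proof}

\section{An extremal counterexample}\label{sec-extremal}

Suppose that Theorem~\ref{th-main} fails for some $k$ and $\epsilon$, which are fixed from now on. We can then choose a sequence of parameters $a\to0$, and a sequence of counterexamples $A$ with $\eta=a\epsilon/3$, in which $n$ grows so quickly that $a\log n\to\infty$. All $o(1)$ terms refer to this sequence, and are uniform over the sets, points, and functions involved. Implied constants may depend on $k$.

We may assume that $A$ lies in a number field. Indeed, take the $\bbq$-algebra generated by $A$ and by the inverses of all non-zero numbers of the form $x-y$ or $\prod_{i\leq k}(x_i-y)-\prod_{k<i\leq 2k}(x_i-y)$, with all variables in $A$. By the Nullstellensatz it has a homomorphism to $\overline{\bbq}$. This is injective on $A$ and preserves every $T_k(F-y)$.

The plan is as follows. In this section we pass to a subset $V\subseteq A$ on which the failure is as strong as possible, and show that all differences in $V$ have height $O(h)$ for an essentially minimal $h$. In Section~\ref{sec-final} we show that, by extremality, balls containing a small proportion of $V$ contribute only $o(h)$ to the product formula. This forces large subsets of $V$ to be equidistributed, which leaves no room for multiplicative relations.

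\subsection{Passing to an extremal subset}
A \emph{system} on $V\subseteq A$ is a collection $\mathcal{F}$ of pairs $(F,y)$, where $y\in V$, $F\subseteq V\setminus\{y\}$, and $F-y$ is regular, such that the sets $F$ paired with any one $y$ are disjoint. Its \emph{weight} is
\[\sum_{(F,y)\in\mathcal{F}}\abs{F}\Lambda(F-y)^a.\]
For each $y\in A$, repeatedly remove from $A\setminus\{y\}$ a subset $F$ maximising $\Lambda(F-y)$, for as long as this maximum exceeds $n^\epsilon$. The removed sets form a system. Since $A$ is a counterexample, they cover more than $n^{-\eta}\abs{A}^2$ pairs $(x,y)$, so the weight is at least $n^{2\eta}\abs{A}^2\geq n^\eta\abs{A}^{2+\eta}$.

Let $\Theta\geq n^\eta$ be the least number such that every system on every $U\subseteq A$ has weight at most $\Theta\abs{U}^{2+\eta}$. Call a system $\mathcal{F}$ on $V\neq\emptyset$ \emph{extremal} if its weight is $(1-o(1))\Theta\abs{V}^{2+\eta}$. Extremal systems exist, and we fix one.

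Let $\mu$ be the uniform probability measure on $V$. We use $\bbp$ and $\bbe$ for the following random choice: pick $(F,y)\in\mathcal{F}$ with probability proportional to $\abs{F}\Lambda(F-y)^a$, and then pick $x\in F$ uniformly. The pairs with $\Lambda(F-y)\leq n^{\epsilon/4}$ have total weight at most $n^{3\eta/4}\abs{V}^2$, so
\begin{equation}\label{eq-large}
\bbp\big(\Lambda(F-y)>n^{\epsilon/4}\big)=1-o(1).
\end{equation}
In particular $\abs{V}>n^{\epsilon/4}$.

Given $U\subseteq V$ and $(F,y)\in\mathcal{F}$, repeatedly remove from $F\cap U$ a subset $F'$ maximising $\Lambda(F'-y)$, for as long as this maximum is at least $a\Lambda(F-y)$. Let $F_U$ be what remains. Either $F_U$ is empty or $\Lambda(F_U-y)<a\Lambda(F-y)$, so Lemma~\ref{lem-regular} gives $\abs{F_U}\ll a\abs{F}$. The removed sets with $y\in U$ form a system on $U$, whose weight is at least $a^a\,\bbp(y\in U,\ x\in U\setminus F_U)$ times that of $\mathcal{F}$. Since $a^a\to1$, we conclude that
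\begin{equation}\label{eq-ext}
\bbp(y\in U,\ x\in U\setminus F_U)\leq(1+o(1))\mu(U)^{2+\eta}.
\end{equation}
We also see that if $\bbp(x,y\in U)=1-o(1)$ then $U$ carries an extremal system.

The first consequence of \eqref{eq-ext} is that $x$ and $y$ cannot be positively correlated. Let $\pi$ be the average of the laws of $(x,y)$ and $(y,x)$.

\begin{lemma}\label{lem-mix}
For any $f:V\to[-1,1]$,
\[\pi(f\otimes1)=\mu(f)+o(1)\quad\text{and}\quad\pi(f\otimes f)\leq\mu(f)^2+o(1).\]
If $(u_x)_{x\in V}$ are vectors of length at most $1$ in a real Hilbert space, then
\[\int\abs{u_x-u_y}^2\,d\pi\geq\int\abs{u_x-u_y}^2\,d(\mu\otimes\mu)-o(1).\]
\end{lemma}
\begin{proof}
Let $\Delta=\pi-\mu\otimes\mu$. By \eqref{eq-ext} and the bound on $\abs{F_U}$ we have $\Delta(1_U\otimes1_U)\leq o(1)$ for all $U$. Given $g:V\to[0,1]$, put each $x$ into $U$ independently with probability $g(x)$ and take expectations. Since $\pi$ vanishes on the diagonal, this gives $\Delta(g\otimes g)\leq o(1)$. Taking $g=(1\pm sf)/2$ with $0<s\leq1$, we obtain
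\[\pm2s\Delta(f\otimes1)+s^2\Delta(f\otimes f)\leq o(1).\]
The first claim follows on letting $s\to0$ slowly, and the second on taking $s=1$.

Together they give $\int(f(x)-f(y))^2\,d\Delta\geq-o(M^2)$ whenever $\abs{f}\leq M$. Let $f$ be the centred Gaussian process on $V$ with covariance $\langle u_x,u_y\rangle$, and apply this bound to its truncation to $[-M,M]$. Truncation changes the expectation of $(f(x)-f(y))^2$, which is $\abs{u_x-u_y}^2$, by an amount tending to $0$ uniformly as $M\to\infty$. Letting $M\to\infty$ slowly proves the last claim.
\end{proof}

\subsection{Heights}
Let $\mathbb{K}$ be a number field containing $V$. For each place $v$ let $\abs{\cdot}_v$ extend the standard absolute value on $\bbq_v$, and put $d_v=[\mathbb{K}_v:\bbq_v]/[\mathbb{K}:\bbq]$. We keep only the archimedean places and the finitely many others at which some non-zero difference of elements of $V$ is not a unit. For real vectors indexed by these places put $\norm{u}=\sum_vd_v\abs{u_v}$. Absolute values, minima, inequalities, and positive and negative parts of vectors are taken coordinatewise. Let $\alpha$ be the indicator vector of the archimedean places, so that $\norm{\alpha}=1$.

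For distinct $x,y\in V$ let $\ell(x,y)=(-\log\abs{x-y}_v)_v$. The product formula and the triangle inequality give
\begin{equation}\label{eq-pf}
\sum_vd_v\ell_v(x,y)=0\quad\text{and}\quad\ell(x,z)\geq\min(\ell(x,y),\ell(y,z))-\alpha.
\end{equation}
Define the \emph{radius} of $U\subseteq V$ to be
\[\min_\tau\max_{\substack{x,y\in U\\ x\neq y}}\norm{\ell(x,y)-\tau}.\]
Let $V_0$ have the least radius among all sets with $\mu(V_0)\geq3/4$. Call this radius $h-1$, let $\tau$ attain it, and put $e(x,y)=\ell(x,y)-\tau$. By \eqref{eq-pf} the sum $\sum_vd_ve_v(x,y)$ is the same for all pairs, and so has absolute value at most $h$. Also $e^-(x,z)\leq e^-(x,y)+e^-(y,z)+\alpha$. Hence, for distinct $x,y,z\in V$,
\begin{equation}\label{eq-tri}
\norm{e^\pm(x,y)}=\tfrac12\norm{e(x,y)}+O(h),\qquad\norm{e(x,z)}\leq\norm{e(x,y)}+\norm{e(y,z)}+O(h).
\end{equation}

By a \emph{relation at $y$} we mean a family of integers $(n_x)_{x\in V\setminus\{y\}}$, not all zero, with
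\[\sum n_x=0,\qquad\sum\abs{n_x}\leq2k,\qquad\prod(x-y)^{n_x}=1.\]
Any relation satisfies $\sum n_xe(x,y)=0$. A non-trivial solution of \eqref{eq-rel} in $F-y$ gives a relation, so by Lemma~\ref{lem-regular}, for $(F,y)\in\mathcal{F}$,
\begin{equation}\label{eq-free}
\text{if $F'\subseteq F$ supports no relation at $y$ then }\abs{F'}\ll\abs{F}/\Lambda(F-y).
\end{equation}

\begin{lemma}\label{lem-height}
There is $V_1\subseteq V$ with $\mu(V_1)=1-o(1)$ such that $\norm{e(x,y)}\ll h$ for all distinct $x,y\in V_1$.
\end{lemma}
\begin{proof}
Fix $y_*\in V_0$, and put $\Phi(z)=\norm{e(z,y_*)}$ and $\Phi(y_*)=0$. Let $Z=\{z:\Phi(z)>Ch\}$, where $C$ is large in terms of $k$. Then $Z$ is disjoint from $V_0$, and by \eqref{eq-tri} it suffices to prove that $\mu(Z)=o(1)$. Also by \eqref{eq-tri}, $\norm{e^+(z,y)}\geq\Phi(z)/3$ for $z\in Z$ and $y\in V_0$. We first show that $\pi(Z\times V_0)=o(1)$.

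For distinct $x,x',y$ put $f_y(x,x')=\min(e^+(x,y),\abs{e(x',y)})$. Considering the two possible signs of $e_v(x',y)$ and using \eqref{eq-pf}, we find that
\begin{equation}\label{eq-share}
f_y(x,x')\leq\abs{e(x,x')}+\alpha.
\end{equation}
If $x$ is in the support of a relation at $y$, then $e^+(x,y)\leq2k\max_{x'}\abs{e(x',y)}$, where $x'$ runs over the rest of the support. Hence $e^+(x,y)\leq2k\sum_{x'}f_y(x,x')$, and some $x'$ satisfies
\begin{equation}\label{eq-partner}
\norm{f_y(x,x')}\geq\norm{e^+(x,y)}/4k^2.
\end{equation}
If $y\in Z$ and $x,x'\in V_0$, then \eqref{eq-share} and \eqref{eq-partner} give $\Phi(y)\leq24k^2h$, which is false. So $V_0$ supports no relation at any $y\in Z$.

Now let $y\in V_0$. Say that distinct $x,x'\in Z$ are \emph{linked at $y$} if $\Phi(x')\leq\Phi(x)$ and $\norm{f_y(x,x')}\geq\Phi(x)/12k^2$. By \eqref{eq-partner}, applied to a point maximising $\Phi$, any relation at $y$ supported in $Z$ has a linked pair in its support. We claim that no pair is linked at $N=48k^2$ different points $y\in V_0$. Otherwise, for any two of them,
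\[\norm{\min(f_y,f_{y'})}\leq\norm{\min(e^+(x,y),e^+(x,y'))}\leq\norm{e(y,y')}+1\leq2h.\]
The maximum of some non-negative numbers is at least their sum minus the sum of their pairwise minima, so $\norm{\max_yf_y}\geq4\Phi(x)-N^2h$. But $\norm{\max_yf_y}\leq3\Phi(x)$ by \eqref{eq-share} and \eqref{eq-tri}, which is a contradiction for large $C$.

For $(F,y)\in\mathcal{F}$, let $F^*$ be $F\cap Z$ if $y\in V_0$, be $F\cap V_0$ if $y\in Z$, and be empty otherwise. Let $m(F,y)$ be the number of pairs in $F^*$ linked at $y$, taken to be zero unless $y\in V_0$. By Tur\'{a}n's theorem, a non-empty $F^*$ has a subset of size at least $\abs{F^*}^2/(\abs{F^*}+2m(F,y))$ with no linked pair, and this subset supports no relation at $y$. By \eqref{eq-free} and the claim,
\[\sum_{(F,y)\in\mathcal{F}}\abs{F}\Lambda(F-y)\frac{\abs{F^*}^2}{\abs{F}^2}\ll\sum_{(F,y)\in\mathcal{F}}\big(\abs{F^*}+m(F,y)\big)\ll\abs{V}^2.\]
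As $\Lambda\geq\Lambda^a$ and $\mathcal{F}$ has weight $\gg n^\eta\abs{V}^2$, it follows that $\bbp(x\in F^*)=o(1)$. That is, $\pi(Z\times V_0)=o(1)$.

Let $\zeta=\mu(Z)\leq1/4$ and $V_0'=V\setminus V_0$. By Lemma~\ref{lem-mix} we now have $\pi(Z\times V_0')=\zeta+o(1)$. The function $f=1_Z+4\zeta1_{V_0'}$ takes values in $[0,2]$ and has $\mu(f)\leq2\zeta$, so Lemma~\ref{lem-mix} gives
\[8\zeta^2-o(1)\leq\pi(f\otimes f)\leq4\zeta^2+o(1).\]
Hence $\zeta=o(1)$.
\end{proof}

By Lemma~\ref{lem-mix} we have $\bbp(x,y\in V_1)=1-o(1)$, so $V_1$ carries an extremal system. We replace $V$ and $\mathcal{F}$ by $V_1$ and this system, keeping $h$, $\tau$, and the set of places. The statements \eqref{eq-large}, \eqref{eq-ext}, \eqref{eq-free}, and Lemma~\ref{lem-mix} hold for every extremal system. In addition we now have $h\geq1$,
\begin{equation}\label{eq-upper}
\norm{e(x,y)}\ll h\quad\text{for all distinct }x,y\in V,
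\end{equation}
and, by the minimality of $V_0$,
\begin{equation}\label{eq-lower}
\text{every $U\subseteq V$ with $\mu(U)\geq9/10$ has radius at least }h-1.
\end{equation}

\section{Equidistribution}\label{sec-final}

\subsection{Overlaps of balls}
For each place $v$ and each $t\in\bbr$ we define a measure $m_{v,t}$ on non-empty subsets of $V$, which we call the balls of depth $t$ at $v$. Put $D=\exp(-\tau_v-t)$. If $v$ is finite, $m_{v,t}$ is the counting measure on the classes of the equivalence relation $\abs{x-y}_v\leq D$. If $v$ is archimedean, we embed $V$ in $\bbc$ using $v$ and intersect it with a closed disc of diameter $D$, whose centre is distributed according to Lebesgue measure divided by the area of the disc.

In both cases the balls containing a given point have total measure $1$, and
\[m_{v,t}\{B:x,y\in B\}=\chi_v(e_v(x,y)-t),\]
where we set $e_v(x,x)=\infty$ and $\chi_v(\infty)=1$. For finite $v$ we have $\chi_v=1_{[0,\infty)}$. For archimedean $v$, the function $\chi_v=\chi$ is non-decreasing, vanishes on $(-\infty,0]$, is positive on $(0,\infty)$, and satisfies $1-\chi(s)\ll\exp(-s)$. Put $\gamma=\int_0^\infty(1-\chi)$. Any two points of a ball of depth $t$ have $e_v(x,y)\geq t$.

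Let $m=\sum_vd_v\int m_{v,t}\,dt$, where a ball is understood to remember its place and depth. A ball is \emph{inner} if $t\geq0$ and \emph{outer} otherwise. For distinct $x,y\in V$ define
\begin{align*}
I(x,y)&=\int_{\mathrm{inner}}1_B(x)1_B(y)\,dm=\sum_vd_v\int_0^\infty\chi_v(e_v(x,y)-t)\,dt,\\
J(x,y)&=\frac12\int_{\mathrm{outer}}(1_B(x)-1_B(y))^2\,dm=\sum_vd_v\int_{-\infty}^0\big(1-\chi_v(e_v(x,y)-t)\big)\,dt.
\end{align*}
Then $I=\norm{e^+}+O(1)$ and $J=\norm{e^-}+O(1)$, so both are $O(h)$. At each place the difference of the two integrals over $t$ is $e_v(x,y)-\gamma\alpha_v$. The product formula therefore takes the form
\begin{equation}\label{eq-IJ}
I(x,y)-J(x,y)=L\quad\text{for all distinct }x,y\in V,
\end{equation}
where $L=O(h)$ does not depend on $x$ or $y$.

Put $\theta=n^{-\epsilon/40}$ and $N_0=\lceil\theta^{-2}\rceil$. A ball is \emph{small} if $\mu(B)\leq\theta$ and \emph{large} otherwise. Let $I_0$ be the part of $I$ coming from small balls. For any of these kernels we write $I(\nu,\nu')=\sum_{x\neq y}\nu(x)\nu'(y)I(x,y)$, the diagonal being omitted.

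\begin{lemma}\label{lem-small}
We have $I_0(\mu,\mu)=o(h)$.
\end{lemma}
\begin{proof}
The kernel $J$ is a squared Hilbert space distance and is $O(h)$. By Lemma~\ref{lem-mix} we have $\bbe J(x,y)\geq J(\mu,\mu)-o(h)$, and so by \eqref{eq-IJ}
\begin{equation}\label{eq-Ilower}
\int_{\mathrm{inner}}\bbp(x,y\in B)\,dm=\bbe I(x,y)\geq I(\mu,\mu)-o(h).
\end{equation}

We next show that the event $x\in F_B$ contributes little. Let $(F,y)\in\mathcal{F}$, and let $B\ni y$ be a ball of depth $t\geq0$ at $v$. If $\prod_{i\leq k}(x_i-y)=\prod_{k<i\leq2k}(x_i-y)$ with $x_i\in F$ and $x_1\in F_B$, then $e_v(x_1,y)\geq t$, and hence $\abs{e_v(x_j,y)}\geq t/2k$ for some $j\neq1$. By Lemma~\ref{lem-regular},
\[\abs{F_B}\ll a\,\#\{x\in F:\abs{e_v(x,y)}\geq t/2k\}.\]
The balls of a given depth and place containing $y$ have measure $1$. Integrating over $t$ and summing over $v$, we get
\[\int_{\mathrm{inner}}\bbp(y\in B,\ x\in F_B)\,dm\ll a\,\bbe\norm{e(x,y)}=o(h).\]

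It remains to consider $\bbp(y\in B,\ x\in B\setminus F_B)$, which vanishes unless $\abs{B}\geq2$. Put $\mu_2(B)=\abs{B}(\abs{B}-1)/\abs{V}^2$. By \eqref{eq-ext} this probability is at most $(1+o(1))\mu_2(B)$ if $B$ is large, since $\theta\abs{V}\to\infty$. If $B$ is small it is at most $3\theta^\eta\mu_2(B)$, and $\theta^\eta=o(1)$ because $a\log n\to\infty$. Thus the left-hand side of \eqref{eq-Ilower} is at most $I(\mu,\mu)-I_0(\mu,\mu)+o(h)$, and the lemma follows.
\end{proof}

By Markov's inequality there is a set of \emph{good} points, of $\mu$-measure $1-o(1)$, on which
\begin{equation}\label{eq-good}
\sum_{x'\neq x}\mu(x')I_0(x,x')=o(h)
\end{equation}
uniformly. A \emph{test function of size $C$} is a function on $V$ of the form
\[g(x)=\text{constant}+\int_{\mathcal{B}}f(B)1_B(x)\,dm,\]
where $\abs{f}\leq1$ and $m(\mathcal{B})\leq Ch$. For example, using balls which contain a fixed point $y$, we see that
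\[x\mapsto\sum_v\pm d_v\int_{s_v}^{t_v}\chi_v(e_v(x,y)-t)\,dt\]
is a test function of size $\sum_vd_v(t_v-s_v)/h$.

\begin{lemma}\label{lem-equi}
Let $C$ be fixed. If $\nu$ is the uniform measure on a set of at least $N_0$ good points, and $g$ is a test function of size $C$, then $\nu(g)=\mu(g)+o(h)$. In particular, for fixed $\delta>0$, at most $2N_0$ good points have $\abs{g(x)-\mu(g)}>\delta h$.
\end{lemma}
\begin{proof}
Let $\sigma=\nu-\mu$, so that $\sum\sigma(x)=0$ and $\sum\sigma(x)^2\leq1/N_0$. By \eqref{eq-IJ},
\[I(\sigma,\sigma)-J(\sigma,\sigma)=-L\sum\sigma(x)^2=o(h).\]
Expanding the square in the definition of $J$ gives $-J(\sigma,\sigma)=\int_{\mathrm{outer}}\sigma(B)^2\,dm$.

Let $\mathcal{L}$ consist of the inner balls which are large or belong to $\mathcal{B}$. A large ball containing $x$ has $\mu(B\setminus\{x\})\geq\theta/2$, and $I=O(h)$, so the balls of $\mathcal{L}$ containing $x$ have measure $O(h/\theta)$. Restoring the diagonal, we see that $\mathcal{L}$ contributes
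\[\int_{\mathcal{L}}\sigma(B)^2\,dm-O\Big(\frac{h}{\theta N_0}\Big)\]
to $I(\sigma,\sigma)$. The other inner balls are small, and contribute at least $-2I_0(\nu,\mu)$, which is $-o(h)$ by \eqref{eq-good}. Therefore $\int_{\mathcal{B}}\sigma(B)^2\,dm=o(h)$, and the first claim follows from the Cauchy-Schwarz inequality. For the second, apply the first separately to the good points with $g-\mu(g)>\delta h$ and to those with $g-\mu(g)<-\delta h$.
\end{proof}

\subsection{Detecting relations with test functions}
If $e_v(x,y)$ were itself a test function, then Lemma~\ref{lem-equi} would prevent a point with unusual valuations from appearing in many relations. It is not one, but a suitable truncation is.

Fix $y\in V$. Call a good point $x\neq y$ \emph{isolated at $y$} if there is a set $E_x\subseteq V\setminus\{x\}$, of size at most $4N_0$, such that every relation at $y$ which is supported on good points and has $n_x\neq0$ also has a point of $E_x$ in its support.

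\begin{lemma}\label{lem-isolated}
Let $c>0$ be fixed. Far enough along the sequence, if $x_0,x_1\neq y$ are good and $\norm{e(x_1,y)-e(x_0,y)}\geq ch$, then at least one of $x_0$ and $x_1$ is isolated at $y$.
\end{lemma}
\begin{proof}
Let $K$ be an integer, large in terms of $c$ and $k$, and let $M\in[2^K,2^{2K}]$ be a power of two to be chosen shortly. Implied constants do not depend on $K$ or $c$. Put
\[u(x)=e(x,y)-\tfrac12\big(e(x_0,y)+e(x_1,y)\big)\quad\text{and}\quad R_v=M\big(2\abs{u_v(x_1)}+\alpha_v\big).\]
By \eqref{eq-upper} we have $\norm{u(x)}\ll h$ for $x\neq y$, and $\sum d_vR_v\ll Mh$. Define
\begin{align*}
g_v(x)&=\int_{-R_v}^{R_v}\chi_v(u_v(x)-t)\,dt,\\
g_v^*(x)&=\int_{R_v/4}^{R_v/2}\big(\chi_v(u_v(x)-t)+1-\chi_v(u_v(x)+t)\big)\,dt.
\end{align*}
Then $g=\sum_v\operatorname{sgn}(u_v(x_1))d_vg_v$ and $g^*=\sum_vd_vg_v^*$ are test functions of size $O(M)$. We have $0\leq g_v,g_v^*\leq2R_v$, and the properties of $\chi_v$ give the following.
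\begin{enumerate}
\item If $\abs{u_v(x)}\leq R_v/2$ then $g_v(x)=u_v(x)+R_v-\gamma\alpha_v+O(\alpha_v/K)$.
\item If $\abs{u_v(x)}>R_v/2$ then $g_v^*(x)\geq R_v/4-\gamma\alpha_v\geq R_v/8$.
\item If $\abs{u_v(x)}\leq R_v/8$ then $g_v^*(x)\ll\alpha_v/K$.
\end{enumerate}
For fixed $x\neq y$ and $v$, the sum of $R_v$ over those powers of two $M$ with $R_v<8\abs{u_v(x)}$ is at most $16\abs{u_v(x)}$. The point $y$ contributes $o(h)$ to $\mu(g^*)$. So by (3) and averaging we can choose $M$ such that $\mu(g^*)\ll h/K$.

By (1) we have $g(x_1)-g(x_0)=2\norm{u(x_1)}+O(1/K)\geq ch/2$. Hence there is $z\in\{x_0,x_1\}$ with
\begin{equation}\label{eq-sep}
\abs{g(z)-\mu(g)}\geq ch/4,
\end{equation}
and by (3) we have $g^*(z)\ll1/K$. Let $E_z$ be the set of good $x\neq z$ at which $g$ or $g^*$ differs from its $\mu$-mean by more than $h/K$. By Lemma~\ref{lem-equi}, $\abs{E_z}\leq4N_0$.

Suppose that $(n_x)$ is a relation at $y$, supported on good points outside $E_z$, with $n_z\neq0$. Then $\sum n_x=0$ and $\sum n_xu_v(x)=0$ for every $v$. If $\abs{u_v(x)}\leq R_v/2$ throughout the support we use (1), and otherwise we use (2). In both cases
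\[\Big\lvert\sum_xn_xg_v(x)\Big\rvert\ll\frac{\alpha_v}{K}+\sum_{x:\,n_x\neq0}g_v^*(x).\]
Summing over $v$ gives $\abs{\sum n_x(g(x)-\mu(g))}\ll h/K$. Every term with $x\neq z$ is $O(h/K)$, so $\abs{g(z)-\mu(g)}\ll h/K$. For large $K$ this contradicts \eqref{eq-sep}. Thus $z$ is isolated.
\end{proof}

\subsection{Completing the proof of Theorem~\ref{th-main}}
Lemma~\ref{lem-isolated} shows that, for many $y$, there are many points at almost the same distance from $y$ at every place. We rule this out using the minimality of $h$ when $h$ is large, and the archimedean places when $h$ is bounded.

\begin{proof}[Proof of Theorem~\ref{th-main}]
Fix a small $c>0$, on which implied constants will not depend. Let $N(y)$ be the set of good points $x\neq y$ which are not isolated at $y$, and let $Y=\{y:\abs{N(y)}\geq N_0\}$.

Let $(F,y)\in\mathcal{F}$, and form a graph on the isolated points of $F$ by joining each $x$ to the points of $E_x$. This has average degree at most $8N_0$, and its independent sets support no relation at $y$. By Tur\'{a}n's theorem and \eqref{eq-free}, the number of isolated points in $F$ is $O(N_0\abs{F}/\Lambda(F-y))$. By \eqref{eq-large} this is $o(\abs{F})$ with probability $1-o(1)$. By Lemma~\ref{lem-mix}, $x$ is good with probability $1-o(1)$. So with probability $1-o(1)$ we have $\abs{N(y)}\geq\abs{F}/2\geq N_0$, and Lemma~\ref{lem-mix} gives
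\[\mu(Y)\geq1/2-o(1).\]
For each $y\in Y$ choose $x_y\in N(y)$, and let $\nu_y$ be the uniform measure on $N(y)$. By Lemma~\ref{lem-isolated},
\begin{equation}\label{eq-circle}
\norm{\ell(x,y)-\ell(x_y,y)}\leq ch\quad\text{for all }x\in N(y).
\end{equation}

We first show that $h\ll1$. Fix $y\in Y$, write $\nu=\nu_y$, and put $D(x,x')=\norm{\ell(x,x')-\ell(x_y,y)}$ for $x\neq x'$. The vector inside this norm has weighted sum zero, so its positive and negative parts both have norm $D/2$. By \eqref{eq-pf} it follows that
\[D(x,x'')\leq D(x,x')+D(x',x'')+2.\]
In particular $D\ll ch+1$ on $N(y)$ by \eqref{eq-circle}, while $D\ll h$ on $V$ by \eqref{eq-upper}. Let $\mathcal{B}$ be the family of balls whose depth at their place $v$ is at least $e_v(x_y,y)$. Then
\[\int_{\mathcal{B}}1_B(x)1_B(x')\,dm=\tfrac12D(x,x')+O(1)\quad\text{for }x\neq x'.\]
We average this identity against $\nu\otimes\mu$, omitting the diagonal. The small inner balls contribute $o(h)$ by \eqref{eq-good}. The outer balls of $\mathcal{B}$ containing a given point have measure $O(h)$, so the small ones contribute $O(\theta h)$. As in Lemma~\ref{lem-equi}, the large balls of $\mathcal{B}$ containing a given point have measure $O(h/\theta)$. Integrating over the large balls of $\mathcal{B}$, we therefore have
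\[\int\nu(B)^2\,dm\ll ch+1+\frac{h}{\theta N_0}\quad\text{and}\quad\int\mu(B)^2\,dm\ll h.\]
The Cauchy-Schwarz inequality now gives
\[D(\nu,\mu)\ll c^{1/2}h+h^{1/2}+o(h).\]
So there are $x\in N(y)$ and $U\subseteq V\setminus\{x\}$ with $\mu(U)\geq9/10$ such that $D(x,x')$ satisfies the same bound for all $x'\in U$. By the triangle inequality for $D$, so does the radius of $U$. Comparing with \eqref{eq-lower}, we conclude that $h\ll1$ provided $c$ is small enough.

For $y\in Y$ now consider the test function, of size $1$,
\[g_y(x)=\sum_{v\mid\infty}d_v\int_0^1\chi\big(e_v(x,y)-e_v(x_y,y)-t\big)\,dt.\]
Since $\int_0^1\chi(s-t)\,dt\leq\abs{s}$, we have $\nu_y(g_y)\leq ch$ by \eqref{eq-circle}. By Lemma~\ref{lem-equi},
\begin{equation}\label{eq-last}
\sum_{y\in Y}\mu(y)\mu(g_y)\ll c+o(1).
\end{equation}

On the other hand, there is $C\ll1$ such that $\norm{e(x,x')}\leq C/4$ for all distinct $x,x'\in V$. Fix $y_*\in V$, and for archimedean $v$ let $Y_v$ be the set of $y\in Y\setminus\{y_*\}$ with $\abs{e_v(y,y_*)}\leq C$ and $\abs{e_v(x_y,y)}\leq C$. The archimedean places have total weight $1$, so by Markov's inequality
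\[\sum_{v\mid\infty}d_v\mu(Y_v)\geq\tfrac12\mu(Y)-o(1)\geq\tfrac14-o(1).\]
In the embedding $v$, the set $Y_v$ lies in a disc of radius $\exp(C-\tau_v)$, which can be partitioned into $O(1)$ cells of diameter at most $\exp(-C-1-\tau_v)$. If $x,y\in Y_v$ share a cell then $e_v(x,y)\geq e_v(x_y,y)+1$, so $v$ contributes at least $d_v\int_0^1\chi$ to $g_y(x)$. By the Cauchy-Schwarz inequality,
\[\sum_{y\in Y}\mu(y)\mu(g_y)\gg\sum_{v\mid\infty}d_v\mu(Y_v)^2\gg1.\]
For small $c$ this contradicts \eqref{eq-last}, and the proof is complete.
\end{proof}

\end{document}
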